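\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sH}{\mathsf H}
\newcommand{\sX}{\mathsf X}
\newcommand{\sn}{\mathsf n}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\title[Complete break-up]{The threshold law for triple ionization and for the complete break-up of Coulomb systems}
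\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the power law by which the probability of complete break-up of $N$ charged quantum particles vanishes at threshold. We assume that no subsystem has an equilibrium, and that the central configurations are nondegenerate and lie on one level of the potential. The exponent is the one predicted by Kuchiev and Ostrovsky. The hypotheses hold for three electrons and a nucleus of any charge $Z\ge1$. This proves the Klar--Schlecht law for triple ionization by a generic localized source ($E^{2.162}$ for lithium). Without the condition on the level, we prove that the true exponent is at most the predicted one.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

This paper concerns the probability that a system of $N$ charged particles, excited to an energy $E$ just above zero, falls apart into $N$ free particles. For two electrons leaving an ion, Wannier \cite{Wa} obtained a power law from classical mechanics and a statistical hypothesis; see \cite{Pe,Ra} for WKB versions. Klar and Schlecht \cite{KS} extended the prediction to three electrons, and Kuchiev and Ostrovsky \cite{KO} gave a formula for any number of fragments. The three-electron law has been tested in experiments \cite{We} and in classical simulations \cite{ER}. For four or more fragments we know of no mathematical proof of any power bound. The closest rigorous works, \cite{HS} and \cite{HMV1,HMV2}, describe waves near unstable directions for Hamiltonians that are smooth at infinity. In our problem the potential is singular on planes extending to infinity. Moreover, for $N\ge4$ a subsystem can undergo a triple collision, so there is no global classical flow.

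Our starting point is the idea of Fournais and Skibsted \cite{FS}, who treat one particle in a slowly decaying potential. A positive virial can replace the Mourre estimate at zero energy. The problem is then semiclassical at infinity, with Planck constant $|x|^{-1/2}$ in the case of Coulomb decay, and the normalized radial momentum $b=|x|^{-1/2}x\cdot\xi$ is a propagation observable uniformly in small $E$.

For a many-body Coulomb system $b$ is still nondecreasing along orbits. It stalls only near the orbits on which the system expands without changing its shape. An orbit on which $b$ becomes large before $|x|\approx1/E$ has gained its speed by binding a cluster. So an orbit that breaks up completely must stay near one of the special shapes until $|x|\approx1/E$. If the unstable deviations from this shape grow like $|x|^{\lambda_j}$, the probability of doing so should be $E^{\sum\lambda_j}$. This is the classical picture that we justify.

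We turn to the precise setting. There are $N\ge3$ particles in $\R^3$ with nonzero charges and positive masses, at most one of which is infinite. With the centre of mass removed, and in the mass metric, the Hamiltonian is
\[
H=-\Delta+V\quad\text{on }L^2(\R^n),\qquad V(x)=\sum_a\frac{q_a}{|x^a|},\qquad n=3(N-1).
\]
Here $a$ runs over the pairs, and $x^a$ is the orthogonal projection of $x$ onto a three-dimensional subspace. The sets $\{x^a=0\}$ are the collision planes. The following is assumed throughout.

\begin{assump}\label{ass}
No subsystem of two or more particles, the whole system included, has a configuration in which all of its internal forces balance.
\end{assump}

Let $\Pi$ be the projection onto the range of the outgoing modified wave operator of the channel in which all particles are free. The \emph{break-up rate} of a source $f\in L^2$ is the density $\sigma_f$ given by
\[
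\|1_J(H)\Pi f\|^2=\int_J\sigma_f(E)\,dE .
\]
Bounds on $\sigma_f$ are meant almost everywhere. If $f$ is the dipole operator applied to a bound state, then $\sigma_f$ is the photo-break-up cross section, up to a factor that is smooth and nonzero at $E=0$.

Put $D=-i\nabla$, $A=\frac12(x\cdot D+D\cdot x)$ and
\[
\rho=\Big(|x|^{-2}+\sum_a|x^a|^{-2}\Big)^{-1/2}.
\]
Thus $\rho$ is comparable to the least distance between two particles. We take sources in the separable Fr\'echet space $\cD$ of functions $f$ with $\langle x\rangle^s\rho^{|\gamma|}\partial^\gamma A^jf\in L^2$ for all $s,\gamma,j$. The derivatives are taken off the collision planes.

Let $U$ be the restriction of $-V$ to the unit sphere $S$. A \emph{central configuration} is a critical point $c$ of $U$ with $U(c)>0$. It is \emph{nondegenerate} if the kernel of the Hessian is the tangent space to its orbit under the rotations of $\R^3$. With $\kappa_j$ the eigenvalues of $U(c)^{-1}\operatorname{Hess}U(c)$, the exponent of \cite{KO} is
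\begin{equation}\label{mu}
\mu(c)=\sum_{\kappa_j>0}\lambda_j^+,\qquad\lambda_j^\pm=\tfrac14\big(-1\pm\sqrt{1+8\kappa_j}\big).
\end{equation}

\begin{thm}[Threshold law]\label{thm:main}
Suppose that all central configurations are nondegenerate and that
\begin{equation}\label{level}
U\text{ takes the same value at all central configurations.}
\end{equation}
Let $\mu=\min_c\mu(c)$. There is a closed subspace $\cD_0\ne\cD$ such that, as $E\to0^+$,
\begin{align*}
c_fE^\mu\le\sigma_f(E)&\le C_fE^\mu\quad(c_f>0)&&\text{for }f\in\cD\setminus\cD_0,\\
\sigma_f(E)&=o(E^\mu)&&\text{for }f\in\cD_0 .
\end{align*}
Every symmetry class for the permutations of identical particles contains sources outside $\cD_0$. If there is no central configuration, then $\sigma_f(E)=O(E^\infty)$ for all $f\in\cD$.
\end{thm}

\begin{thm}[Triple ionization]\label{thm:three}
Let $Z\ge1$ and
\[
H=\sum_{i=1}^3\Big(-\Delta_{x_i}-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}.
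\]
Then Assumption \ref{ass} and the hypotheses of Theorem \ref{thm:main} hold, and
\[
\mu=\tfrac12\big(\sqrt{1+8\kappa}-1\big),\qquad
\kappa=\frac{6\sqrt3\,Z-5+\sqrt{108Z^2+1}}{4(\sqrt3\,Z-1)} .
\]
For $Z=1,2,3$ this gives $\mu\approx2.826,\ 2.270,\ 2.162$.
\end{thm}

One half of the law does not need \eqref{level}.

\begin{thm}[General lower bound]\label{thm:lower}
Let $c$ be any nondegenerate central configuration, and let $\mu'>\mu(c)$. Then the set of $f\in\cD$ with $\sigma_f(E)=O(E^{\mu'})$ is meagre.
\end{thm}

\begin{remarks}
\begin{enumerate}[\normalfont 1)]
\item The space $\cD$ contains the Schwartz space. It also contains the polynomial multiples of eigenfunctions with isolated eigenvalues, by dilation analyticity \cite{BC}, exponential decay and interior elliptic estimates. So the upper bound applies to photoionization.
\item We do not decide whether a given dipole source lies in $\cD_0$, and we do not prove that $E^{-\mu}\sigma_f(E)$ converges. The space $\cD_0$ is described in terms of the zero-energy solution in \eqref{Nf}.
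\item We have no upper bound when \eqref{level} fails, as it does for four electrons. An orbit can then visit several central configurations in turn.
\item For an atom with a given number of electrons, Assumption \ref{ass} fails for at most finitely many $Z$. At an equilibrium, $Z$ is a critical value of the semialgebraic function $\sum|x_i-x_j|^{-1}/\sum|x_i|^{-1}$.
\end{enumerate}
\end{remarks}

We write $x=r\omega$ with $\omega\in S$, $\tau=\log r$, $R(z)=(H-z)^{-1}$ and $\langle T\rangle_u=\langle u,Tu\rangle$. The component of $\xi$ orthogonal to $\omega$ is $\xi_\perp$. Off the collision planes we use standard semiclassical analysis, in particular the sharp G\aa rding inequality, wave front sets and the propagation estimate along bicharacteristics; see \cite{Zw} and \cite[Appendix E]{DZ}.

Section \ref{sec:lap} contains resolvent bounds at the threshold. In Section \ref{sec:bar} we make $b$ strictly increasing, also at collisions, and bound $\sigma_f$ from both sides by the mass of the outgoing wave near the central configurations. This mass is computed in Section \ref{sec:loc}. Theorems \ref{thm:main} and \ref{thm:lower} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:three} in Appendix \ref{app}.

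\section{Limiting absorption principle at the threshold}\label{sec:lap}

Hardy's inequality in $\R^3$ gives
\begin{equation}\label{hardy}
\|\rho^{-1}u\|\le C\|\nabla u\|,\qquad\|\rho^{-1}u\|_{L^2(S)}\le C\|u\|_{H^1(S)}.
\end{equation}

\begin{lemma}\label{lem:force}
$|\nabla V|\ge c\rho^{-2}$ for some $c>0$.
\end{lemma}

\begin{proof}
If not, there is by homogeneity a sequence with $\rho=1$ along which all forces tend to zero. Along a subsequence each $x^a$ converges or tends to infinity, and at least one converges. The particles that stay at bounded distance from this pair tend to an equilibrium, against Assumption \ref{ass}.
\end{proof}

\begin{prop}\label{prop:lap}
There is $s>0$ such that for $z=E+i\eta$ with $0\le E\le1$ and $0<\eta\le1$,
\begin{align}
\|\langle x\rangle^{-s}R(z)^j\langle x\rangle^{-s}\|_{L^2\to H^2}&\le C,\qquad j=1,2,\label{lap1}\\
\|\langle x\rangle^{-3/4}R(z)\langle x\rangle^{-3/4}\|_{L^2\to H^2}&\le C/E.\label{lap2}
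\end{align}
In particular $\langle x\rangle^{-s}R(z)\langle x\rangle^{-s}$ is Lipschitz continuous up to $\eta=0$ and $E=0$.
\end{prop}

\begin{proof}
We use differential inequalities as in \cite{Mo,JMP,FS}. For $0<\theta\le\frac12$ let
\[
R_\theta=(e^{-2i\theta}D^2+e^{-i\theta}V-z)^{-1}.
\]
For $u=R_\theta g$, the imaginary part of $e^{i\theta}\langle u,g\rangle$ gives
\begin{equation}\label{quad}
\|Du\|^2+|z|\,\|u\|^2\le C\theta^{-1}|\langle u,g\rangle| .
\end{equation}
The adjoint operator is the complex conjugate one, so this bound also shows that $R_\theta$ exists. The virial identity $i[H,A]=2D^2+V$ gives $\partial_\theta R_\theta=[R_\theta,A]$.

The function $\rho V$ is bounded and has gradient $O(1/\rho)$. Pairing the equation with $\rho Vu$ and using \eqref{hardy} and \eqref{quad}, we get $\|\rho^{1/2}Vu\|^2\le C\theta^{-1}\int|ug|$. By Lemma \ref{lem:force} and an integration by parts,
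\[
c\|\rho^{-3/4}u\|^2\le-\int V\dv\big(\rho^{5/2}|u|^2\nabla V\big)\le C\|\rho^{1/2}Vu\|\,\|Du\| .
\]
Hence $\|Du\|^2+\|r^{-3/4}u\|^2\le C\theta^{-1}\int|ug|$.

Apply this to $\phi u$, where $\phi$ runs through bounded regularizations of $(L^2+r^2)^{3/8}$. The commutator $[D^2,\phi]$ contributes at most $C\theta^{-1}L^{-1/4}$ times the left side. It is absorbed if $L=C'\theta^{-4}$, and we obtain $\|R_\theta\langle x\rangle^{-3/2}\|\le C\theta^{-4}$. Thus
\[
\|\langle x\rangle^{-3/2}R_\theta^j\langle x\rangle^{-3/2}\|\le C\theta^{-8},\qquad j=1,2.
\]
Put $f_\theta=\sum_{k\le8}(-\theta A)^kf/k!$, so that $(\partial_\theta+A)f_\theta=O(\theta^8)$. Then $\langle g_{-\theta},R_\theta^jf_\theta\rangle$ has a bounded derivative in $\theta$. Therefore $|\langle g,R(z)^jf\rangle|$ is bounded in terms of $\|\langle x\rangle^{3/2}A^kf\|$ and $\|\langle x\rangle^{3/2}A^kg\|$ with $k\le9$. All iterated commutators of $H$ with $A$ are $H$-bounded, so each factor $R(-i)$ gains one power of $A$ at the cost of one power of $\langle x\rangle$. The resolvent equation now yields \eqref{lap1}.

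For \eqref{lap2} let $T_\theta=\langle A\rangle^{-3/4}\langle\theta A\rangle^{-1/4}$ and $\Phi=E\,T_\theta R_\theta T_\theta$. By \eqref{quad},
\[
\|\Phi(\tfrac12)\|\le C,\qquad\|\partial_\theta\Phi\|\le C\theta^{-3/4}\|\Phi\|^{1/2}.
\]
So $\|\Phi(0)\|\le C$, and we change the weights as before.
\end{proof}

Let $\sigma_f^+(E)$ be the limit as $L\to\infty$ of
\[
\limsup_{\eta\to0^+}\frac\eta\pi\,\|1_{\{\rho>L\}}R(E+i\eta)f\|^2,
\]
and define $\sigma_f^-(E)$ in the same way with $\liminf$.

\begin{lemma}\label{lem:sigma}
For $f\in\cD$ we have $\sigma^-_f\le\sigma_f\le\sigma_f^+$ almost everywhere on $(0,1)$.
\end{lemma}

\begin{proof}
Asymptotic completeness \cite{De,SS} says that the bound states and the ranges of the channel wave operators span $L^2$. So the upper and lower limits of $\|1_{\{\rho>L\}}e^{-itH}g\|^2$ as $t\to\infty$ both tend to $\|\Pi g\|^2$ as $L\to\infty$. Take $g=1_J(H)f$, with $J\subset(0,1)$ an interval, and take Abel means in $t$. Since $H$ has no eigenvalue in $[0,1]$, Plancherel's formula shows that these means equal
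\[
\int_J\frac\eta\pi\|1_{\{\rho>L\}}R(E+i\eta)f\|^2\,dE+o(1).
\]
The integrand is bounded by \eqref{lap1}, so Fatou's lemma applies in both directions.
\end{proof}

To study $u=R(E+i\eta)f$ at a scale $R\gg1$ we put
\[
h=R^{-1/2},\quad e=ER,\quad\eta_1=R^{3/2}\eta,\quad u_R(x)=R^{n/2-3/4}u(Rx).
\]
With $f_R$ the correspondingly rescaled source,
\[
(P-ih\eta_1)u_R=f_R,\qquad P=h^2D^2+V-e,\qquad\eta_1\|u_R\|^2=\eta\|u\|^2 .
\]
The symbol of $P$ is $p=\xi^2+V-e$. We take $0\le e\le1$. A quantity is \emph{tempered} if it is $O(h^{-C})$ for some $C$.

\section{Propagation through collisions}\label{sec:bar}

\subsection{Classical mechanics}

We use McGehee's variables \cite{McG}
\[
b=r^{1/2}\omega\cdot\xi,\qquad\zeta=r^{1/2}\xi_\perp,\qquad\ell=er .
\]
They satisfy $rp=b^2+\zeta^2-U-\ell$ and $r^{3/2}\{p,b\}=rp+\zeta^2+\ell$. To make the bracket strictly positive we add a small multiple of a weighted force. A similar correction is used for Langevin dynamics in \cite{HM}. Put
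\[
Y=-\rho^3(\nabla V)_\perp,\qquad W=-r\,Y\cdot\nabla V,\qquad B=r^{-1/2}(x+\varepsilon Y)\cdot\xi .
\]
The field $Y$ is Lipschitz and homogeneous of degree one, and $|Y|\le\min(C\rho,\,rW^{1/2})$. The function $W=W(\omega)\ge0$ vanishes exactly at the critical points of $U$. Lemma \ref{lem:force} gives
\begin{equation}\label{W}
r/\rho\le C(1+W).
\end{equation}
So the critical set is compact, and $U\ne0$ on it. By analyticity there are finitely many critical values. Fix $U_0\in C^\infty(S)$ equal to $U$ near the critical set. Then $|U-U_0|\le CW$.

We also need a function of the kind introduced by Yafaev \cite{Ya}. It is a convex function $m$, homogeneous of degree one and smooth off $0$, with $|\nabla m-\omega|\le10^{-2}$. For each $a$ it is independent of $x^a$ in a conic neighbourhood of $\{x^a=0\}\setminus\{0\}$.

To construct it, take the maximum of $(1+\delta^{\dim L})|\pi_Lx|$ over $L=\R^n$ and all nonzero intersections $L$ of collision planes. Here $\pi_L$ is the orthogonal projection and $\delta$ is small. At a point with $x^a=0$, a maximizing $L$ lies in $\{x^a=0\}$, since otherwise $L\cap\{x^a=0\}$ would give a larger value. Mollify this maximum, and let $m$ be the gauge function of the sublevel set at height $1$. The bound on $\nabla m$ follows from convexity, because $m/r$ is close to $1$. We have
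\begin{equation}\label{yaf}
\{p,\nabla m\cdot\xi\}\ge-\nabla m\cdot\nabla V\ge-C_mr^{-2}.
\end{equation}

Fix $K\ge2$ with $K^2\ge32\exp(8)\,C_m$ and $K\ge1+U(c)^{1/2}$ for all central configurations $c$. The number $\varepsilon>0$ will be small, depending only on $V$, $U_0$ and $K$.

A \emph{profile} is a smooth function $v(\tau,\omega)$ with the following properties. For $r\le1$, $r^{1/2}v$ is a nonzero constant. For $r\ge\frac12$, all derivatives of $v$ are bounded, $|v|+|\partial_\tau v|\le4K$, and
\begin{equation}\label{adm}
\inf\Big[\varepsilon^2\big(W+(v^2-U_0)^2\big)-2v\partial_\tau v-8|\nabla_\omega v|^2\Big]>0 .
\end{equation}
So $v^2$ may decrease, and it may increase slowly as long as it avoids the values of $U$ at the central configurations. The \emph{inner barrier} of the profile is
\[
\gamma=r^{1/2}(B-v)=(x+\varepsilon Y)\cdot\xi-r^{1/2}v .
\]

An \emph{outer barrier} is given by the same formula up to a radius $r_1>1$, near which $v=K(r_1/r)^{1/2}$. For $r\ge r_1$ it is $\gamma=\phi_1(r)\gamma_0$, where
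\begin{gather*}
\gamma_0=\big((1-\phi)\nabla m+\phi\,r^{-1}(x+\varepsilon Y)\big)\cdot\xi-k_0(r),\\
rk_0'=-\phi k_0,\qquad k_0(r_1)=Kr_1^{-1/2}.
\end{gather*}
Here $\phi_1>0$ is smooth, equal to $r$ near $r_1$ and equal to $1$ for large $r$. The function $\phi(r)\le1$ is a symbol of order $-\frac12$, equal to $1$ near $r_1$, with $|r\phi'|\le\phi$ and $1\le(r/r_1)^{1/2}\phi\le2$. Thus $k_0$ decreases to a limit $k_\infty\ge\exp(-4)Kr_1^{-1/2}$.

In both cases we write $\gamma=X\cdot\xi-k$ and $\Gamma=\Re(X\cdot hD)-k$. Put $d=1$ for an inner barrier and $d=\langle x\rangle^{-1}$ for an outer one, and let
\[
\cQ(u)=\int\Big(d^{3/2}\big(|hDu|^2+\rho^{-1}|u|^2\big)+\langle x\rangle^{-3/2}|u|^2\Big)dx .
\]

\begin{lemma}\label{lem:pos}
For each barrier there is a real function $a$ with $|a|+r|\nabla a|\le Cd^{3/2}$ such that for small $h$, as forms on $H^1$,
\[
\tfrac ih[P,\Gamma]\ge c\,\cQ+\Re(aP)-C\,\Gamma\langle x\rangle^{-3/2}\Gamma .
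\]
\end{lemma}

\begin{proof}
Since $x\cdot Y=0$ and $Y$ is homogeneous of degree one, $\xi\cdot(\nabla Y)\xi$ depends only on $\xi_\perp$. So where $X=x+\varepsilon Y$ we have
\begin{equation}\label{bracket}
\{p,\gamma\}=p+e+\xi^2+\varepsilon W/r+O(\varepsilon)\xi_\perp^2-2\xi\cdot\nabla k .
\end{equation}

\emph{The region $r\le1$.} Here $\nabla k=0$. Take $a=1+\varepsilon^2U_0$. Since $U_0U=U_0^2+O(W)$ and $U_0^2+W>0$, we get from \eqref{W} that $\{p,\gamma\}-ap\ge\frac12\xi^2+c/\rho$.

\emph{The region $r\ge\frac12$ with $X=x+\varepsilon Y$.} On $\gamma=0$ we have $b=v-z$, where $|z|\le\varepsilon\min(C,W^{1/2})|\zeta|$. Hence
\[
b^2-b(v+2\partial_\tau v)\ge-2v\partial_\tau v-8K|z|,\qquad rp=v^2-U_0+O(\ell+\zeta^2+W).
\]
With $a=1-\varepsilon^2(v^2-U_0)$, \eqref{bracket} gives on $\gamma=0$
\begin{equation}\label{key}
r\big(\{p,\gamma\}-ap\big)\ge\tfrac12(\ell+\zeta^2+\varepsilon W)+\varepsilon^2(v^2-U_0)^2-2v\partial_\tau v-8|\nabla_\omega v|^2 .
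\end{equation}
By \eqref{adm} and \eqref{W} the right side is at least $\frac12\zeta^2+cr/\rho$.

\emph{The region $r\ge r_1$ of an outer barrier.} On $\gamma_0=0$ we have $|k_0-\omega\cdot\xi|\le|\xi|/50$. The term $-\{p,k_0\}=2\phi k_0\,\omega\cdot\xi/r$ therefore nearly cancels the term $-2\phi(\omega\cdot\xi)^2/r$ that comes from differentiating $r^{-1}$. The term containing $\phi'$ is at most $\phi\xi^2/(25r)$ in size. By \eqref{yaf} and the choice of $K$,
\[
\{p,\gamma_0\}-\frac\phi rp\ge\frac\phi r\Big(\frac34\xi^2+\frac{\varepsilon W}r\Big)-\frac{C_m}{r^2}
\ge\frac\phi r\Big(\frac12\xi^2+\frac{\varepsilon W}r+\frac{k_0^2}{32}\Big).
\]

The lower bounds used here are quadratic in $\xi$. So the estimates extend off $\gamma=0$ at the cost of a multiple of $\langle x\rangle^{-3/2}\gamma^2$. Let $a_0(r)$ be the coefficient of $x+\varepsilon Y$ in $X$. Joining the choices of $a$ by a partition of unity in $r$, we find
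\begin{multline}\label{symb}
\{p,\gamma\}-ap\ge\tfrac13a_0\xi_\perp^2+c\big(d^{3/2}(\xi^2+\rho^{-1})+\langle x\rangle^{-3/2}\big)\\-C\langle x\rangle^{-3/2}\gamma^2 .
\end{multline}
For $r\le\frac12$ the first $\xi_\perp$ may be replaced by $\xi$.

\emph{Quantization.} Inequality \eqref{symb} implies the pointwise inequality between the corresponding Hermitian forms in $(u,hDu)$. We have $X\cdot hD-k=\Gamma+O(h)$. The form $\frac ih[P,\Gamma]-\Re(aP)$ differs from the integral of the left side by
\[
h^2\Re\int\bar u\,\nabla(\dv X-a)\cdot\nabla u .
\]
The part $\varepsilon a_0\nabla\dv Y$ of this gradient is tangent to the spheres and is $O(\varepsilon a_0/\rho)$. By \eqref{hardy} it contributes at most
\[
C\varepsilon\int a_0\big(|hD_\perp u|^2+h^2r^{-2}|u|^2\big),
\]
with $C$ independent of the profile. The rest of the gradient is $O(\varepsilon^2/r)$ for $r\le\frac12$ and $O(d/r)$ elsewhere. For small $\varepsilon$, Hardy's inequality shows that all these terms are absorbed by the first term in \eqref{symb}, up to an error $O(h)\cQ(u)$.
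\end{proof}

\subsection{Commutator estimates}

Although $X$ is not smooth, commutators with $\Gamma$ can be iterated. Let $\mathcal A$ be the algebra of functions $\Phi(x,(x^a)_a)$, where $\Phi$ is smooth when all its arguments are nonzero and remains bounded under all products of the operators $|x|\partial_x$ and $|x^a|\partial_{x^a}$. It contains $\rho/r$, $\rho/|x^a|$, $\nabla\rho$, $\rho V$ and $Y/\rho$. The fields $\rho\partial_j$, $x\cdot\nabla$ and $r\nabla m\cdot\nabla$ preserve $\mathcal A$ and map $\log\rho$ into $\mathcal A$. For the last field this holds because $(\nabla m)^a=0$ near $x^a=0$.

Now
\[
\tfrac ih[hD_j,\Gamma]=\partial_jX\cdot hD-\tfrac{ih}2\partial_j\dv X-\partial_jk .
\]
By induction, the $j$-fold commutator $P_j$ of $P$ with $i\Gamma/h$ is a finite sum of forms $\langle T_1u,d^j\Phi T_2u'\rangle$, with $\Phi\in\mathcal A$ and $T_i\in\{hD_l,\rho^{-1/2},h\rho^{-1}\}$. Consequently
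\begin{equation}\label{Pj}
P_j\ \ (j\ge2)\quad\text{and}\quad aP_j\ \ (j\ge1)\quad\text{are bounded relative to }\cQ .
\end{equation}

The group $e^{it\Gamma/h}$ acts by composition with the flow of $X$, times a Jacobian factor and a phase. The flow changes $r$ and $\rho$ by bounded factors for $|t|\le1$. The same bounds and \eqref{hardy} then show that the group is uniformly bounded in the norm $\cQ^{1/2}$ for $|t|\le1$.

To use only such $t$ we make the following convention. For real $G\in C_c^\infty(\R)$, let $G_h$ be obtained by multiplying $\widehat G(s)$ by $\chi(h^{1/2}s)$, where $\chi\in C_c^\infty$ is even and equals $1$ near $0$. Then $G_h-G=O(h^\infty)$ in the Schwartz space. Put
\[
\mathbf G=G_h(\Gamma),\qquad\mathbf F=F_h(\Gamma),\qquad F_h(\lambda)=\int_\lambda^\infty G_h^2 .
\]
These operators move supports by a flow time $O(h^{1/2})$. On compactly microlocalized states off the collision planes they act as pseudodifferential operators, as one sees by straightening $X$.

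The next proof follows the pattern of \cite{GIS} and \cite[Section 4]{FS}.

\begin{lemma}\label{lem:flux}
For each barrier, every sufficiently small interval $I=(-\iota,\iota)$ has the following property. Given a real $G\in C_c^\infty(I)$ and $M,M'>0$, there are finitely many real $G_j\in C_c^\infty(I)$ such that
\[
\eta_1\langle\mathbf F\rangle_\psi\le C\sum_j\Big(h^{-1}|\langle g,\mathbf F_j\psi\rangle|+|\langle\mathbf G_jg,a\mathbf G_j\psi\rangle|\Big)+Ch^M
\]
whenever $\psi\in H^2$, $\cQ(\psi)\le h^{-M'}$, $\eta_1>0$ and $g=(P-ih\eta_1)\psi$.
\end{lemma}

\begin{proof}
Write $\mathbf F$ and $\mathbf G$ as Fourier integrals, and apply Taylor's formula to $e^{-it\Gamma/h}Pe^{it\Gamma/h}$. This expands $[P,\mathbf F]$ and $[P,\mathbf G]$ in terms $h^jP_jF_h^{(j)}(\Gamma)$ and $h^jP_jG_h^{(j)}(\Gamma)$. By \eqref{Pj}, the remainders are bounded by $\cQ$ times any desired power of $h$.

Expand $F_h^{(j)}=-(G_h^2)^{(j-1)}$ by Leibniz' rule, and commute one factor to the left of $P_j$. The result is
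\[
\langle\tfrac ih[P,\mathbf F]\rangle_\psi=-\langle P_1\rangle_{\mathbf G\psi}+O(\mathcal E),\qquad
\mathcal E=h\sum_l\cQ\big(G_h^{(l)}(\Gamma)\psi\big)+h^M,
\]
where the sum is finite. The left side equals $2\eta_1\langle\mathbf F\rangle_\psi+O(h^{-1}|\langle g,\mathbf F\psi\rangle|)$. In the same way, since $\langle a\rangle_{\mathbf G\psi}$ is real,
\[
\Re\langle a\mathbf G\psi,P\mathbf G\psi\rangle=\Re\langle a\mathbf G\psi,\mathbf Gg\rangle+O(\mathcal E).
\]
Finally, $\lambda G(\lambda)=\tilde G(\lambda)G(\lambda)$ for some $\tilde G\in C_c^\infty$ with $|\tilde G|\le\iota$, and $\tilde G_h(\Gamma)$ has norm at most $\iota+O(h)$ on weighted $L^2$ spaces. Thus
\[
\|\langle x\rangle^{-3/4}\Gamma\mathbf G\psi\|^2\le2\iota^2\cQ(\mathbf G\psi)+O(h^\infty).
\]
For small $\iota$, Lemma \ref{lem:pos} gives
\[
2\eta_1\langle\mathbf F\rangle_\psi+\tfrac c2\cQ(\mathbf G\psi)\le Ch^{-1}|\langle g,\mathbf F\psi\rangle|+|\langle\mathbf Gg,a\mathbf G\psi\rangle|+C\mathcal E .
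\]
As $\mathbf F\ge0$, this inequality with $G^{(l)}$ in place of $G$ bounds the terms of $\mathcal E$. Each substitution gains a factor $h$, so finitely many suffice.
\end{proof}

\begin{cor}\label{cor:inner}
Let $\Gamma$ be an inner barrier. Suppose that $\langle x\rangle^sf_R$ is tempered in $L^2$ and that $1_{(-\infty,\iota]}(\Gamma)f_R=O(h^\infty)$. Let $\vartheta$ be smooth and constant outside a compact set. Then for all $M$ and all real $G\in C_c^\infty(I)$,
\[
\|\mathbf F\vartheta u_R\|_{L^2(r\le h^{-M})}+\|\mathbf G\vartheta u_R\|_{L^2(r\le h^{-M})}=O(h^\infty),
\]
uniformly in $0\le\eta\le1$.
\end{cor}

\begin{proof}
Let first $\eta\ge h^{M_1}$. Then $u_R$ is tempered in $H^2$, and Lemma \ref{lem:flux} gives $1_{(-\infty,\lambda]}(\Gamma)u_R=O(h^\infty)$ for every $\lambda<\iota$. The $j$-fold commutator of $\vartheta$ with $\Gamma$ is $O(h^j)$, so the same holds for $\vartheta u_R$. For $\eta<h^{M_1}$ we compare with $\eta=h^{M_1}$. By Proposition \ref{prop:lap} the error is $O(h^{M_1-C})$, with $C$ independent of $M_1$.
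\end{proof}

Suppose that \eqref{level} holds, and call the common value $v_0^2$. If there are no central configurations, put $v_0=1$. Let $\chi_0\in C^\infty(S;[0,1])$ vanish near the central configurations. For small $\delta>0$ there is a \emph{rising profile}, by which we mean one with
\begin{equation}\label{rising}
v=-\tfrac12v_0r^{-1/2}\ \text{ for }r\le1,\qquad v=v_0-\delta+2\delta\chi_0\ \text{ for large }r.
\end{equation}
Indeed, first let $v$ increase slowly to $v_0-\delta$, and then add $2\delta\chi_0$ slowly. On $\supp\chi_0$ the first term in \eqref{adm} is bounded below uniformly in $\delta$, while the last one is $O(\delta^2)$.

Corollary \ref{cor:inner} applies to this profile and any fixed $f\in\cD$. In fact $f_R=O(h^\infty)$ in $r\ge\frac12$, and in $r\le1$ the operator $\Gamma-v_0/2$ is $h$ times a scale invariant operator that preserves $\cD$.

\subsection{Bounds on the break-up rate}

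From now on $u=R(E+i0)f$, unless $\eta$ is mentioned, and
\[
w=r^{n/2-3/4}u
\]
in the unscaled variables.

\begin{prop}\label{prop:upper}
Assume \eqref{level}. Let $\mathcal O\subset S$ be an open set containing the central configurations, and let $\ell_0>0$. There is $\ell_1\in(0,\ell_0)$ such that for $f\in\cD$,
\[
\sigma_f^+(E)\le C\int_{\ell_1/8\le Er\le\ell_1}\int_{\mathcal O}|w|^2\,d\omega\,d\tau+O(E^\infty).
\]
\end{prop}

\begin{proof}
Take a rising profile with $\supp(1-\chi_0)\subset\mathcal O$, and let it have its final form for $r\ge r_0\ge4$. Define an outer barrier as follows. Its profile is $(v_0+2\delta)r^{-1/2}$ for $r\le1$. It decreases to $v_0+\delta$ and keeps this value on $r_0\le r\le8r_0$. It then increases slowly to $K+1$, and finally decreases to $K$ at some $r_1$.

The two barriers coincide where $r_0\le r\le8r_0$ and $\chi_0=1$. Use the same $I$ for both, with $\iota<k_\infty/4$. Fix $e>0$ with $8r_0e<\ell_0$ and $32e\le k_\infty^2$, and take $R=e/E$.

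Let $\vartheta(r)$ be $0$ for $r\le2r_0$ and $1$ for $r\ge4r_0$. Apply Lemma \ref{lem:flux} to the outer barrier, with $\eta>0$, $\int G^2=1$ and $\psi=\vartheta u_R$. By \eqref{lap2}, $\cQ(\psi)$ is tempered uniformly in $\eta$. We have $g=[P,\vartheta]u_R+O(h^\infty)$.

The part of $g$ away from the cone over $\supp(1-\chi_0)$ contributes $O(h^\infty)$, by Corollary \ref{cor:inner} for the rising profile. Interior elliptic estimates handle the rest, and we get
\begin{equation}\label{up1}
\limsup_{\eta\to0}\eta_1\langle\mathbf F\rangle_\psi\le C\int_{r_0\le r\le8r_0,\ \omega\in\mathcal O}|u_R|^2dx+O(h^\infty),
\end{equation}
with $\eta=0$ on the right.

Now fix $h$. As $\eta\to0$, the vectors $\psi_\eta=\eta_1^{1/2}\psi$ are bounded in $H^2$ and tend to zero locally, and $P\psi_\eta\to0$. Let $\chi_L$ be a cutoff to $\rho>L/2$ that equals $1$ for $\rho>L$ and has first and second derivatives $O(1/L)$. Up to errors $O(1/L)+o(1)$, we have $\|hD\chi_L\psi_\eta\|^2=e\|\chi_L\psi_\eta\|^2$, and hence
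\[
\|(\Gamma+k_\infty)\chi_L\psi_\eta\|^2\le4e\|\chi_L\psi_\eta\|^2 .
\]
By Chebyshev's inequality, at least half of the mass of $\chi_L\psi_\eta$ lies in $\Gamma\le-k_\infty/2$, where $F_h\ge\frac12$. Since $[\mathbf F,\chi_L]=O(1/L)$, it follows that
\[
\|\chi_L\psi_\eta\|^2\le C\langle\mathbf F\rangle_{\psi_\eta}+O(1/L)+o(1),
\]
with $C$ independent of $h$. Let $\eta\to0$ and then $L\to\infty$, and use \eqref{up1}.
\end{proof}

\begin{prop}\label{prop:lower}
Take $R=1/E$, and let $c$ be a central configuration. Let $\chi\in C_c^\infty(T^*\R^n)$ be supported sufficiently close to a point of the outgoing orbit along the ray $\R_+c$ in $\{p=0\}$. Then
\[
\|\Op(\chi)u_R\|^2\le C\sigma_f^-(E)+O(E^\infty).
\]
Here $f$ may depend on $E$, provided that $\langle x\rangle^sf_R$ is tempered in $L^2$ and is $O(h^\infty)$ outside every neighbourhood of $0$.
\end{prop}

\begin{proof}
Let $\beta=|\xi-c|^2+|\xi-\omega|^2+r^{-1/2}$. For small $\delta$ the set $\{\beta\le\delta\}$ lies over a cone that avoids the collision planes. On this set
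\[
\{p,\beta\}=-4\xi_\perp^2/r-r^{-3/2}\omega\cdot\xi+O(r^{-2})\le-\tfrac12r^{-3/2}.
\]
Let $\varphi(x)$ be a conic cutoff that equals $1$ near this set and vanishes near the collision planes. For real $G\in C_c^\infty(0,\delta)$ and $\eta>0$ put
\[
F(\lambda)=\int_\lambda^\infty G^2,\qquad M(G)=\|\Op(r^{-3/4}G(\beta))u_R\|^2 .
\]
Commute $P$ with $\varphi\Op(F(\beta))\varphi$ in the Weyl calculus for the metric $\langle x\rangle^{-2}dx^2+d\xi^2$. The sharp G\aa rding inequality gives
\[
M(G)\le C\eta_1\|\varphi u_R\|^2+ChM(\tilde G)+O(h^\infty),
\]
where $\tilde G\in C_c^\infty(0,\delta)$ equals $1$ near $\supp G$. By \eqref{lap2}, $M(\tilde G)$ is tempered, so iteration removes the second term. Taking the lower limit as $\eta\to0$, we get $M(G)\le C\sigma_f^-(E)+O(h^\infty)$ at $\eta=0$.

Along the given orbit $\beta>0$ and $\beta\to0$. The propagation estimate on a compact piece of the orbit completes the proof.
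\end{proof}

\section{Outgoing waves near a central configuration}\label{sec:loc}

In this section the variables are unscaled, $\ell=Er$, and $h=r^{-1/2}$ depends on $\tau$. Operators $\Op(\cdot)$ act on $S$, with symbols that are smooth in $(\omega,\zeta,\ell)$ and cut off to a compact set.

Let $\cC$ be the orbit of a nondegenerate central configuration under rotations and under permutations of identical particles. We write $v_0^2$ and $\mu$ for the values of $U$ and $\mu(\cdot)$ on $\cC$.

\subsection{The unstable manifold}

On $\{p=0,\ b>0\}$ we use $\tau$ as time. The Hamilton flow becomes the flow of the vector field $\sH$ given by
\[
\dot\omega=\zeta/b,\qquad\nabla_\tau\zeta=-\tfrac12\zeta+\nabla U/(2b),\qquad\dot\ell=\ell,
\]
where $b=(U+\ell-\zeta^2)^{1/2}$. We identify $\cC$ with the manifold of equilibria $\cC\times\{\zeta=0,\ \ell=0\}$.

Let $\theta_j$ be orthonormal coordinates at $c\in\cC$ that diagonalize $\operatorname{Hess}U$. The linearization of $\sH$ has the eigenvalues $1$ and $\lambda_j^\pm$ from \eqref{mu}. Those with real part at most $-\frac12$ are the $\lambda_j^-$ with $\kappa_j\ge0$. The corresponding covectors are
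\begin{equation}\label{cov}
\zeta_j-v_0\lambda_j^+\theta_j,\qquad\kappa_j\ge0 .
\end{equation}
By nondegeneracy $\cC$ is normally hyperbolic. So it has a smooth local unstable manifold $\Lambda$, which contains every orbit that stays near $\cC$ for all negative times \cite{HPS}.

The normal bundle of $\cC$ in $S$ splits according to the sign of the Hessian. Using the exponential map we write $\omega=(\alpha,\beta)$. Here $\alpha$ lies in the total space of the positive bundle, with fibre norm $|\alpha|$, and $\beta$ lies in the negative fibre. Then $(\alpha,\ell)$ are coordinates on $\Lambda$. In them $\sH=\sX+\ell\partial_\ell$, where $\sX=\sX(\alpha,\ell)$ is a vector field in $\alpha$ that vanishes for $|\alpha|=0$. With $q=|\alpha|^2+\ell$ and $\ell\ge0$, we have on $\Lambda$
\begin{equation}\label{X}
\sH q\ge cq,\qquad\dv\sX=\mu+O(q^{1/2}).
\end{equation}
Let $\cJ$ be the ideal of smooth functions near $\cC$ that vanish on $\Lambda$.

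\begin{lemma}\label{lem:gen}
There are $\nu\in(0,\frac1{12}]$ and finite columns $y$ and $g$ of real functions in $\cJ$ with the following properties.
\begin{enumerate}[\normalfont(i)]
\item $\sH y=M_yy$ and $\sH g=M_gg$, with smooth matrices. On $\cC$ the eigenvalues of $M_y$ have real part at most $-\nu$, and those of $M_g$ have real part at most $-\frac12$.
\item The entries of $y$ generate $\cJ$. At each point of $\cC$, the differentials of the entries of $g$ have the same span as \eqref{cov}.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a flow on a fibre bundle over $\Lambda$ covers that of $\sH$, and that over $\cC$ it has a section of equilibria which attracts linearly in the fibres. The unstable manifold of this section is then a smooth invariant section over $\Lambda$. We use this fact twice.

The field $\sH$ acts as a derivation on the vector bundles $\mathcal E_j=\cJ^j/\cJ^{j+1}$ over $\Lambda$. Over $\cC$, let $\mathcal F_j$ be the spectral subbundle for real part at most $-\frac12$. It is the dominant subbundle for the push-forward of functions, so it attracts in the Grassmann bundle. Hence it extends to an invariant subbundle $\mathcal F_j$ over $\Lambda$.

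Add to $\mathcal F_j$ a bundle such that the sum is trivial, and give this bundle the derivation $\nabla_{\sH}-1$ for some connection. Project a frame of the sum to $\mathcal F_j$. This gives a column $g^{(j)}$ in $\cJ^j$ that spans $\mathcal F_j$ and satisfies
\[
(\sH-M_j)g^{(j)}\in\cJ^{j+1},
\]
where the eigenvalues of $M_j$ on $\cC$ have real part at most $-\frac12$. The same construction for $\mathcal E_1$ gives $y$, the error in $\cJ^2$ being included in $M_yy$.

Fix $L\ge1/(2\nu)$ and take $g^{(L)}=y^{\otimes L}$. For $j=L-1,\dots,1$ we correct $g^{(j)}$ so that $(\sH-M_j)g^{(j)}$ lies in the ideal generated by $g^{(j+1)},\dots,g^{(L)}$. Suppose that, modulo this ideal, the error $e_i$ lies in $\cJ^i$ with $j<i<L$. On columns of sections of $\mathcal E_i/\mathcal F_i$, the eigenvalues of $\sH-M_j$ over $\cC$ have positive real part. So, by the fact above, $(\sH-M_j)s=-e_i$ has a smooth solution in that bundle. Adding a representative of $s$ to $g^{(j)}$ moves the error to $\cJ^{i+1}$.

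Let $g$ consist of all the $g^{(j)}$. Its matrix is block triangular.
\end{proof}

We work in $\Omega=\{q<\delta_0^2,\ |\beta|<\delta_0\}$, with $\delta_0$ small. Bounds are uniform on $\{q\le\delta'^2\}$ for each $\delta'<\delta_0$. We have $|\beta|<\delta_0/2$ on $\Lambda$, and we tacitly insert a cutoff in $\beta$ that equals $1$ there.

\subsection{Two families of solutions}

The equation $(H-E)u=0$ is equivalent to
\begin{equation}\label{cyl}
\big(\partial_\tau^2+\Delta_S-(\tfrac n2-1)^2+h^{-2}(U+\ell)\big)r^{-1/4}w=0 .
\end{equation}
Near $\Lambda$, the symbolic calculus factors this operator as
\[
(\partial_\tau+ih^{-1}\cL_0)(\partial_\tau-ih^{-1}\cL_0)+O(h^\infty),
\]
where $\cL_0$ has principal symbol $b$. The first factor is elliptic on $\Lambda$. So a solution that is microlocalized on $\Lambda$ satisfies
\begin{equation}\label{first}
\partial_\tau w=ih^{-1}\cL w+O(h^\infty),\qquad\cL=\cL_0-ih/4 .
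\end{equation}
Let $\sn(\tau,\alpha)\,d\alpha$ be the push-forward of $|w|^2d\omega$ under $\omega\mapsto\alpha$. We consider $u=R(E+i0)f$ in $\Omega\cap\{r\ge R_0\}$ for the following two families.

\smallskip
\noindent{\bf Family I.} Condition \eqref{level} holds, $f\in\cD$ is fixed, $R_0=1$, and $E\ge0$ is small.

\smallskip
\noindent{\bf Family II.} The parameter $R_0=h_0^{-2}$ is large. Either $E=R_0^{-L}$ with a fixed $L\ge3$, or $E=0$ and \eqref{level} holds. Fix $c\in\cC$. Choose the coordinates $\theta=(\theta',\theta'')$ at $c$ so that $\theta'$ are functions of $\alpha$ and the $n''$ coordinates $\theta''$ describe $\beta$. Let $\chi\in C_c^\infty$ with $\chi(0)=1$, and put
\begin{equation}\label{w0}
w_0=h_0^{-n''/4}\chi\big(h_0^{-1/3}\theta',h_0^{-1/2}\theta''\big)\exp\Big(\frac{iv_0}{2h_0}\sum_{\kappa_j>0}\lambda_j^+\theta_j^2\Big).
\end{equation}
Solve \eqref{first} for $R_0/8\le r\le8R_0$, with the value $w_0$ at $r=R_0$. After a conic cutoff this gives $u_1$ with $(H-E)u_1=O(h_0^\infty)$. Its wave front set is the outgoing orbit along $\R_+c$. The source is $f=[H,\vartheta]u_1$, where $\vartheta=\vartheta(r/R_0)$ is $0$ for $r\le R_0/4$ and $1$ for $r\ge R_0/2$. Each seminorm of $f$ in $\cD$ is $O(R_0^C)$, with $C$ independent of $L$.

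\begin{lemma}\label{lem:wf}
In both families $u$ is polynomially bounded in $r$. Over $\Omega$ it is microlocally $O(r^{-\infty})$ off $\Lambda$, uniformly in the family. In Family II, $w=w_0+O(h_0^\infty)$ at $r=R_0$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{lap1}. For the second it suffices to take any sequence in the family, and scales $R\to\infty$ with $R\ge R_0$ and $ER$ convergent, and to study the wave front set of $u_R$ off the collision planes.

Suppose first that $R/R_0\to\infty$. We claim that $B\ge v_0$ on the wave front set. In Family I, apply Corollary \ref{cor:inner} to \eqref{rising} with $\chi_0=0$, at a scale that is a small fixed multiple of $R$. Then let $\delta\to0$. The same argument works in Family II if $E=0$ and $R\ge R_0^2$, because then $(\Gamma-v_0/2)^jf_R=O(R^{C-j/4})$.

In the remaining cases $R$ is bounded by a power of $R_0$. We then use the scale $R_0/8$ and a nonincreasing profile with
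\begin{equation}\label{falling}
v=v_0r^{-1/2}\ \text{ for }r\le1,\qquad v=v_0-\delta\ \text{ for }r\ge2 .
\end{equation}
Condition \eqref{adm} holds for small $\delta$, since $U$ has finitely many critical values. On the wave front set of the source we have $B=v_0$ and $2\le r\le4$, so $\gamma\ge\delta$ there. Corollary \ref{cor:inner} again gives the claim.

Let $\mathcal O_1$ be a small fixed neighbourhood of $\cC$ in $S$, and take $\delta_0$ much smaller still. Over $\mathcal O_1$, the relations $B\ge v_0$ and $b^2+\zeta^2=U+\ell$ force $\zeta$ to be small. The backward orbit of a point of the wave front set stays in that set. By \eqref{key}, with $v$ the current value of $B$, we have $\sH B\ge c(\zeta^2+W)$ along it. Also $|\dot\omega|\le C|\zeta|$.

So a backward orbit from $\Omega$ that left $\mathcal O_1$ would lower $B$ by a fixed amount. This is impossible, because $B\le v_0+O(\delta_0^2)$ at its starting point. The orbit therefore stays near $\cC$ and lies in $\Lambda$.

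Suppose now that $R/R_0$ is bounded, in Family II. The profiles \eqref{falling} give $B\ge v_0\max(1,r^{-1/2})$ on the wave front set at the scale $R_0/8$. A backward orbit from $\Omega$ that missed the source would stay over $\mathcal O_1$ as above, and would violate this bound for small $r$. So only the orbit along $\R_+c$ is present. Finally, $u-\vartheta u_1$ obeys the same lower bound on $B$ and has no source in $r\le2R_0$. It is therefore $O(h_0^\infty)$ over that part of $\Omega$.
\end{proof}

\subsection{Regularity along the unstable manifold}

The next lemma is a version of the test module estimates of Hassell, Melrose and Vasy \cite{HMV1}. Put
\[
s_y=R_0^{-1/4}(r/R_0)^{-\nu},\qquad s_g=R_0^{-1/3}(r/R_0)^{-1/2},\qquad\delta_1=R_0^{-1/6}.
\]
For $r\ge R_0$ these satisfy
\begin{equation}\label{scales}
h\le s_g=h/\delta_1\le s_y\le\delta_1r^{-\nu}.
\end{equation}

\begin{lemma}\label{lem:reg}
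There is $C_0$ such that for all $k$, uniformly in either family,
\[
\|\Op(y)^{\otimes k}w\|\le C_kr^{C_0}s_y^k,\qquad\|\Op(g)^{\otimes k}w\|\le C_kr^{C_0}s_g^k .
\]
The norms are local $L^2$ norms in $\Omega$ at fixed $\tau$.
\end{lemma}

\begin{proof}
We first check the bounds at $r=R_0$, with $C_0=0$. In Family I they follow from elliptic regularity. On \eqref{w0}, the operators \eqref{cov} gain $h_0^{2/3}$, while $\theta''$ and $\zeta''$ gain $h_0^{1/2}$, and $\theta'$ and $\zeta'$ gain $h_0^{1/3}$. Each of them produces a function of the same form. Moreover $\ell\le h_0$. By Taylor's formula at $c$ and Lemma \ref{lem:gen}, each factor $\Op(g)$ gains $h_0^{2/3}$ and each factor $\Op(y)$ gains $h_0^{1/2}$, as required.

We propagate the bound for $g$. For $y$, replace the rate $\frac12$ by $\nu$. Let $w_k=\Op(g)^{\otimes k}w$. By \eqref{first} and Lemma \ref{lem:gen},
\[
(\partial_\tau-ih^{-1}\cL)w_k=\Op(M)w_k+\sum_{j<k}h^{k-j}\Psi_{kj}w_j+O(h^\infty),
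\]
with bounded pseudodifferential operators $\Psi_{kj}$. Here $M$ is the sum of $k$ commuting copies of $M_g$. Lyapunov's equation gives a smooth positive matrix $T$ with $TM+M^*T\le(1-k)T$ on $\cC$.

Let $\chi$ be a nonincreasing cutoff, and put $a=\chi(q)\exp(-L_1q)T$. For large $L_1$, \eqref{X} gives
\[
\sH a+aM+M^*a\le(2-k)a
\]
in a neighbourhood of $\Lambda$. By Lemma \ref{lem:wf} we may cut $a$ off to this neighbourhood. Since $\cL-\cL^*=O(h)$, the sharp G\aa rding inequality for systems shows that $\mathcal E=\langle\Op(a)\rangle_{w_k}$ obeys
\[
\partial_\tau\mathcal E\le(2C_1-k)\mathcal E+Ch\|w_k\|^2+C\|w_k\|\sum_{j<k}h^{k-j}\|w_j\|+O(h^\infty).
\]
The norms are taken over a slightly larger set, and $C_1>0$ does not depend on $k$.

We show by induction on $k$ that $\|w_k\|=O(r^{t}s_g^k)$ for every $t>C_1$. This holds for some $t$, because $w$ is polynomially bounded. If it holds for a given $t>C_1$, then integration of the last inequality gives it for every exponent larger than $\max(t-\frac14,\frac12(t+C_1))$. Repeating this step proves the claim.
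\end{proof}

For a pseudodifferential operator $\Psi$, let $\sn[\Psi]\,d\alpha$ be the push-forward of $\Re(\bar w\,\Psi w)\,d\omega$.

\begin{lemma}\label{lem:dens}
Suppose that $\sn\le C\mathsf m(\tau)$ locally in $\Omega$, where $\mathsf m\ge r^{-\mu}$. Then for all $\epsilon>0$, locally in $\Omega$,
\begin{equation}\label{grad}
|\nabla_\alpha\sn|\le Cr^\epsilon\delta_1^{-1}\mathsf m .
\end{equation}
If the principal symbol of $\Psi$ is real and lies in $\cJ$, then
\begin{equation}\label{small}
|\sn[\Psi]|+|\nabla_\alpha\sn[\Psi]|\le Cr^{-\nu/2}\mathsf m .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:gen} (ii) and the implicit function theorem, the ideal generated by $g$ locally contains functions $\zeta_j'-\beta_j(\theta,\zeta'',\ell)$ with $\beta_j$ real. Put $Z_j=D_{\theta_j'}-h^{-1}\beta_j^w$, where $\beta_j^w$ is the Weyl quantization in $\theta''$ alone. Since $\beta_j^w$ is symmetric on $L^2(d\theta'')$, the inner product of that space satisfies
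\[
\partial_{\theta_j'}\langle w_1,w_2\rangle=\langle iZ_jw_1,w_2\rangle+\langle w_1,iZ_jw_2\rangle .
\]
Lemma \ref{lem:reg} and \eqref{scales} give $\|Z^\gamma\Psi w\|\le Cr^{C_0}\delta_1^{-|\gamma|}$ for every $\Psi$. By Sobolev's inequality,
\begin{equation}\label{smooth}
|\partial_\alpha^\gamma\sn[\Psi]|\le C_\gamma r^{C_2}\delta_1^{-|\gamma|},
\end{equation}
with $C_2$ independent of $\gamma$. Interpolation between \eqref{smooth} and $\sn\le C\mathsf m$ gives \eqref{grad}.

For \eqref{small} we may take $\Psi$ self-adjoint, at the cost of a term $O(h)$, which is smaller than the ones below. Let $\chi(\alpha)$ be a cutoff adapted to a cube of side $\delta_1$. Its $j$-fold commutator with $\Psi$ is $O((h/\delta_1)^j)$. So Lemma \ref{lem:reg} gives $\|\Psi^k\chi w\|\le C_kr^{C_0}s_y^k$. Now use
\[
\|\Psi\chi w\|\le\|\chi w\|^{1-1/k}\|\Psi^k\chi w\|^{1/k}
\]
with $k$ large. It follows that the mean of $|\sn[\Psi]|$ over the cube is $O(r^\epsilon s_y\mathsf m)$. Interpolating with \eqref{smooth} on the cube, we get
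\[
|\sn[\Psi]|+\delta_1|\nabla_\alpha\sn[\Psi]|\le Cr^{2\epsilon}s_y\mathsf m .
\]
By \eqref{scales} this implies \eqref{small}.
\end{proof}

\subsection{Transport of the density}

Let $J(\alpha,\ell)$ be the exponential of the integral of $\dv\sX-\mu$ over the backward orbit of $(\alpha,\ell)$ in $\Lambda$. By \eqref{X} it is continuous and positive, and $J=1$ on $\cC$. With $b$ evaluated on $\Lambda$, put
\[
\widehat\sn=(r/R_0)^\mu Jb\,\sn .
\]

\begin{prop}\label{prop:trans}
Uniformly in either family, $\widehat\sn$ is locally bounded in $\Omega$. Its values at two points of the same orbit in $\Lambda$, with radii $R_0\le r_1\le r_2$, differ by $O(r_1^{-\nu/2})$.
\end{prop}

\begin{proof}
By \eqref{cyl}, the current $\Re(\bar w\,hDw)$ on $\R\times S$ has divergence $O(r^{-\infty})$. Push it forward, and let $j$ and $j'$ be the components along $\tau$ and $\alpha$. By \eqref{first}, $j=\sn[\cL]+O(r^{-\infty})$. On $\Lambda$ we have $d\alpha(\zeta)=b\sX$. So both $j-b\sn$ and $j'-j\sX$ are of the form treated in \eqref{small}.

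Suppose that $\sn\le C(r/R_0)^{-\mu}r^t$ locally, for some $t\ge0$. This is true for large $t$. Then
\[
|j-b\sn|+|\partial_\tau j+\dv(j\sX)|\le C(r/R_0)^{-\mu}r^{t-\nu/2}.
\]
Hence the derivative of $(r/R_0)^\mu Jj$ along orbits is $O(r^{t-\nu/2})$. Backward orbits stay in the sublevel sets of $q$. At $r=R_0$ the density $\sn$ is bounded, by \eqref{w0} in Family II, and so $j$ is bounded there by \eqref{small}.

Integration now gives the assumed bound with $\max(0,t-\nu/4)$ in place of $t$. After finitely many steps we reach $t=0$, and both assertions follow.
\end{proof}

For $E=0$, each $c\in\cC$ is an orbit by itself. So under \eqref{level} the limit
\begin{equation}\label{Nf}
N_f(c)=\lim_{\tau\to\infty}v_0r^\mu\,\sn(\tau,c)\big|_{E=0}
\end{equation}
exists for every $f\in\cD$, uniformly in $c\in\cC$. The map $f\mapsto N_f(c)^{1/2}$ is a pointwise limit of continuous seminorms on $\cD$. It is therefore a continuous seminorm.

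\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

If there is no central configuration, apply Proposition \ref{prop:upper} with $\mathcal O$ empty. Otherwise the central configurations form finitely many orbits $\cC$. Let $\cD_0$ be the set of $f$ with $N_f(c)=0$ for all $c$ of minimal exponent. It is a closed subspace.

Fix $f$ and an orbit $\cC$, with exponent $\mu_\cC$. Let $c(\alpha,\ell)\in\cC$ be the backward limit of $(\alpha,\ell)\in\Lambda$. Apply Proposition \ref{prop:trans} with $r_2=\ell/E$ and $r_1$ fixed. As $E\to0$, the point of the orbit at radius $r_1$ tends to $c(\alpha,\ell)$. By Proposition \ref{prop:lap} and elliptic regularity, $u$ converges locally uniformly to the zero-energy solution. Letting $r_1\to\infty$ afterwards, we obtain
\begin{equation}\label{limit}
\lim_{E\to0}E^{-\mu_\cC}\,\sn\big(\log(\ell/E),\alpha\big)=\frac{N_f(c(\alpha,\ell))}{\ell^{\mu_\cC}\,Jb},
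\end{equation}
locally uniformly for $\ell>0$ and $q<\delta_0^2$.

Proposition \ref{prop:upper} and Lemma \ref{lem:sigma} now give $\sigma_f=O(E^\mu)$, and $\sigma_f=o(E^\mu)$ if $f\in\cD_0$.

Suppose that $N_f(c)>0$ and $\mu(c)=\mu$. Fix a small $\ell>0$ and take $R=1/E$. By \eqref{limit} and Lemma \ref{lem:wf}, $u_R$ has mass at least $c'E^\mu$ in each neighbourhood of the outgoing point over $\ell c$. Proposition \ref{prop:lower} gives the lower bound.

To see that $\cD_0\ne\cD$, take Family II with $E=0$ and with $c$ of minimal exponent. By \eqref{w0} and Proposition \ref{prop:trans},
\[
R_0^{-\mu}N_f(c)=c_0+o(1)\quad\text{as }R_0\to\infty,\qquad c_0>0,
\]
while $R_0^{-\mu}N_f(c')=o(1)$ for every other $c'\in\cC$. A nontrivial permutation of identical particles does not fix $c$. So for large $R_0$ the projection $f'$ of $f$ onto any symmetry class also has $N_{f'}(c)>0$. \qed

\subsection{Proof of Theorem \ref{thm:lower}}

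By \eqref{lap1}, the numbers $\sigma_f^\pm(E)^{1/2}$ are Lipschitz functions of $f\in\langle x\rangle^{-s}L^2$, uniformly in $E$. The sets
\[
\{f\in\cD:\sigma_f\le CE^{\mu'}\text{ a.e. on }(0,1)\}
\]
are closed, convex and balanced. Suppose that their union is not meagre. Then there is a continuous seminorm $|\cdot|$ on $\cD$ such that $\sigma_f\le|f|^2E^{\mu'}$ almost everywhere, for each $f$. By separability and Lemma \ref{lem:sigma}, for almost every $E$,
\begin{equation}\label{contra}
\sigma_f^-(E)\le|f|^2E^{\mu'}\quad\text{for all }f\in\cD .
\end{equation}

For such $E$, take Family II at $c$ with $R_0=E^{-1/L}$. Proposition \ref{prop:trans} gives $\sn(\tau,c)\ge c'(r/R_0)^{-\mu(c)}$ for $Er\le\delta_0^2/2$. By \eqref{grad}, half of this bound persists within distance $c''r^{-\epsilon}\delta_1$ of $c$. Take $\epsilon=1/L$. Proposition \ref{prop:lower} then yields
\[
\sigma_f^-(E)\ge c'''R_0^{-2n}E^{\mu(c)} .
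\]
Since $|f|=O(R_0^C)$ with $C$ independent of $L$, this contradicts \eqref{contra} for large $L$ and small $E$. \qed

\appendix
\section{Verification of the hypotheses for three electrons}\label{app}

We prove Theorem \ref{thm:three}. Equilibria and, up to scale, central configurations are the solutions of
\begin{equation}\label{cc}
\frac{Zx_i}{r_i^3}-\sum_{j\ne i}\frac{x_i-x_j}{|x_i-x_j|^3}=\lambda x_i,\qquad r_i=|x_i|,
\end{equation}
with $\lambda=0$ and $\lambda>0$ respectively.

\smallskip
\noindent{\bf Proper subsystems.} At an equilibrium the potential vanishes, by Euler's identity. This excludes pairs and purely electronic subsystems. An equilibrium of the nucleus and two electrons would be collinear. But since $Z\ge1$, the electron nearest to the nucleus is then pulled inwards.

\smallskip
\noindent{\bf Collinear configurations.} Two of the three electrons lie on the same side of the nucleus. Compare the innermost and the outermost electron on that side. The function $Z/t^2-1/(t+t')^2$ decreases in $t>0$ for $t'>0$, and so does $Z/t^2$. The repulsion within that side pushes the innermost electron inwards and the outermost one outwards. So the inward force is larger on the innermost electron. This contradicts \eqref{cc} with $\lambda\ge0$.

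\smallskip
\noindent{\bf Non-collinear configurations.} Write \eqref{cc} as $\sum_jT_{ij}x_j=0$. The matrix $T$ is symmetric, with
\[
T_{ij}=|x_i-x_j|^{-3}\quad(i\ne j),\qquad\sum_jT_{ij}=Zr_i^{-3}-\lambda .
\]
The $x_j$ span at least a plane, so $T$ has rank one. As its off-diagonal entries are positive, $T_{ij}=t_it_j$ with all $t_i>0$.

Let $a_i$ be the side of the electron triangle opposite to $x_i$. Then $t_i=t_1t_2t_3a_i^3$. Hence
\[
\sum_ia_i^3x_i=0,\qquad Zr_i^{-3}=\lambda+Ca_i^3,
\]
with $C>0$ independent of $i$. Since $\lambda\ge0$, the second relation shows that $a_1>a_2$ implies $a_1r_1\ge a_2r_2$.

Let $A_i$ be the angle at $x_i$, and let $\Sigma=\sum a_i^3$. The first relation gives $\Sigma x_1=a_2^3(x_1-x_2)+a_3^3(x_1-x_3)$, and likewise for $x_2$. Therefore
\begin{align*}
\Big(\frac{\Sigma\,a_1r_1}{a_1a_2a_3}\Big)^2&=a_2^4+a_3^4+2a_2^2a_3^2\cos A_1,\\
\Big(\frac{\Sigma\,a_2r_2}{a_1a_2a_3}\Big)^2&=a_1^4+a_3^4+2a_1^2a_3^2\cos A_2 .
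\end{align*}
If $a_1>a_2$, then $\cos A_1<\cos A_2$ and $\cos A_2>0$, so $a_1r_1<a_2r_2$. This is a contradiction. Thus the triangle is equilateral and centred at the nucleus.

With $r_i=1$ we find $\lambda=Z-1/\sqrt3>0$. So Assumption \ref{ass} and \eqref{level} hold.

\smallskip
\noindent{\bf The Hessian.} The $\kappa_j$ are the eigenvalues of $1-\lambda^{-1}V''$ on the eight-dimensional orthogonal complement of $x$. Three of them vanish because of rotations. A common displacement normal to the plane gives $1-Z/\lambda<0$.

The remaining four directions are spanned by the displacements
\[
\delta x_k=\exp(2\pi ik/3)(s\,\mathbf e_k+t\,\mathbf e_k')
\]
and their complex conjugates. Here $\mathbf e_k$ and $\mathbf e_k'$ are the radial and tangential unit vectors in the plane. For each pair, the components of the relative displacement along and across the side both have modulus $\frac{\sqrt3}2|s+it|$. So the form of $-V''$, per electron, is
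\[
2Z|s|^2-Z|t|^2-k|s+it|^2,\qquad k=\frac1{4\sqrt3}.
\]
Its eigenvalues are $Z/2-k\pm(9Z^2/4+k^2)^{1/2}$. They give
\[
\kappa_\pm=\frac{6\sqrt3\,Z-5\pm\sqrt{108Z^2+1}}{4(\sqrt3\,Z-1)},
\]
each with multiplicity two, and $\kappa_-<0<\kappa_+$. The configuration is therefore nondegenerate, and \eqref{mu} gives $\mu=\frac12(\sqrt{1+8\kappa_+}-1)$. \qed

\end{document}
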